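\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
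\newcommand{\fl}{\mathfrak{l}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\title[Transcendence of Taylor coefficients]{Transcendence of Taylor coefficients of modular forms at non-CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The arithmetic of Taylor expansions of modular forms around CM points rests on the algebraicity of the normalized value of the non-holomorphic Eisenstein series $E_2^*$. In 1976, Katz asked whether this property characterizes CM points among the points with algebraic $j$-invariant. Here we prove that it does. More generally, we show that an abelian variety of Hilbert--Blumenthal type over $\Qb$ has complex multiplication as soon as one non-zero antiholomorphic de Rham class is algebraic. As a consequence, we prove in weight $2$ the expected converse to a theorem of Bruinier, Ono, and Rhoades: a newform without complex multiplication is never the shadow of a mock modular form with algebraic coefficients.
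\end{abstract}

\maketitle

\section{Introduction}

A modular form can be expanded around any point $\tau_0=x_0+iy_0$ of the upper half-plane $\HH$, just as it can around a cusp. If $f$ has weight $k\in\frac12\Z$, this expansion reads
\begin{equation}\label{eqtaylor}
(1-w)^{-k}f\left(\frac{\tau_0-\overline{\tau_0}w}{1-w}\right)=\sum_{n=0}^\infty \partial^nf(\tau_0)\frac{(-4\pi y_0w)^n}{n!}\qquad(|w|<1),
\end{equation}
where $D:=\frac1{2\pi i}\frac{d}{d\tau}$ and $\partial:=D-\frac{k}{4\pi y}$ is the raising operator (see \cite[Section 5]{Zagier}). Suppose that $f$ has algebraic Fourier coefficients and that $\tau_0$ is a CM point. Then the numbers $\partial^nf(\tau_0)/\eta(\tau_0)^{2k+4n}$ are algebraic, where $\eta$ is the Dedekind eta function. Their congruences were studied in integral weight by Datskovsky and Guerzhoy \cite{DG} and by Larson and Smith \cite{LS}. Following a conjecture of Romik \cite{Romik}, Guerzhoy, Mertens, and Rolen \cite{GMR} studied their periodicity modulo powers of split primes in half-integral weight (see also \cite{KM}).

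It is natural to ask whether there are any other points at which \eqref{eqtaylor} has algebraic coefficients after normalization. If $j(\tau_0)$ is algebraic, then the normalized values of holomorphic modular forms at $\tau_0$ are algebraic, whether or not $\tau_0$ is a CM point. The derivatives $\partial^nf$ involve just one further function,
\[
E_2^*(\tau):=1-24\sum_{n\geq1}\sigma_1(n)q^n-\frac{3}{\pi y}\qquad(q:=e^{2\pi i\tau}).
\]
So the problem comes down to the following question of Katz.

\begin{question}[{\cite[Section 4.0]{Katz}}]\label{qKatz}
Suppose that $j(\tau_0)$ and $E_2^*(\tau_0)/\eta(\tau_0)^4$ are both algebraic. Must $\tau_0$ be a CM point?
\end{question}

Let $\omega_1,\omega_2$ be a basis of the lattice $2\pi\eta(\tau_0)^2(\Z+\Z\tau_0)$, which has algebraic invariants when $j(\tau_0)\in\Qb$, and let $\eta_1,\eta_2$ be the quasi-periods. Then
\begin{equation}\label{eqs}
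s:=\frac{E_2^*(\tau_0)}{12\,\eta(\tau_0)^4}=\frac{\eta_1\overline{\omega_2}-\eta_2\overline{\omega_1}}{\omega_1\overline{\omega_2}-\omega_2\overline{\omega_1}}.
\end{equation}
Grothendieck's period conjecture thus predicts a positive answer. However, the algebraicity of $s$ is a \emph{quadratic} relation among periods. The theorems of Masser \cite{Masser} and W\"ustholz \cite{Wustholz} control linear relations, and the lower bound of Chudnovsky \cite{Chudnovsky} for the transcendence degree does not exclude this one. Our first result answers Question~\ref{qKatz}.

\begin{theorem}\label{thmTaylor}
Let $f\neq0$ be a modular form of positive weight $k\in\frac12\Z$ for a congruence subgroup, with algebraic Fourier coefficients, and let $\tau_0\in\HH$.
\begin{enumerate}
\item Suppose that $j(\tau_0)$ is algebraic and that $\tau_0$ is not a CM point. Then $E_2^*(\tau_0)/\eta(\tau_0)^4$ is transcendental, and so is $\partial^nf(\tau_0)/\eta(\tau_0)^{2k+4n}$ for every $n>\ord_{\tau_0}f$.
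\item There exists $\Omega\in\C^\times$ such that $\partial^nf(\tau_0)/\Omega^{2k+4n}$ is algebraic for all $n\geq0$ if and only if $\tau_0$ is a CM point.
\end{enumerate}
\end{theorem}

\begin{remark*}
In particular, no Taylor coefficient of $\Delta$, or of the Jacobi theta function, vanishes at a non-CM point with algebraic $j$-invariant. This analogue of Lehmer's problem was considered at CM points and at generic points by O'Sullivan and Risager \cite{OR}.
\end{remark*}

The number $s$ records the position of the antiholomorphic line in the de Rham cohomology of an elliptic curve. Our main theorem concerns this position for abelian varieties with real multiplication. Throughout, $\Qb\subset\C$.

\begin{theorem}\label{thmmain}
Let $A$ be an abelian variety over $\Qb$ such that $\End(A)\otimes\Q$ contains a totally real field $F$ of degree $\dim A$. If the subspace
\[
H^{0,1}(A)\subset H^1(A(\C),\C)=H^1_{\mathrm{dR}}(A/\Qb)\otimes\C
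\]
contains a non-zero element of $H^1_{\mathrm{dR}}(A/\Qb)$, then $A$ has complex multiplication.
\end{theorem}

This generality is what is needed for an application to mock modular forms. Let $g=\sum b(n)q^n$ be a newform of weight $k\geq2$ with coefficient field $F_g$. Bruinier, Ono, and Rhoades \cite{BOR} call a harmonic Maa{\ss} form $\cM$ of weight $2-k$ \emph{good} for $g$ if its shadow $\xi_{2-k}\cM$ is $g/\|g\|^2$, its principal part at $\infty$ lies in $F_g[q^{-1}]$, and its other principal parts are constant. They show that such forms exist, and that the holomorphic part $\sum c^+(n)q^n$ has algebraic coefficients if $g$ has complex multiplication \cite[Theorem 1.3]{BOR}. For all other $g$ the coefficients are expected to be transcendental in general (see \cite{BOR,GKO,FonsecaP}). We prove this for $k=2$.

\begin{theorem}\label{thmmock}
Let $\cM$ be a harmonic Maa{\ss} form of weight $0$ for $\Gamma_1(N)$ with cuspidal shadow and with holomorphic part $\sum c^+(n)q^n$.
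\begin{enumerate}
\item If all $c^+(n)$ are algebraic, then the shadow of $\cM$ is a linear combination of forms $g(m\tau)$ in which $g$ is a newform with complex multiplication.
\item Suppose that $\cM$ is good for a newform $\sum b(n)q^n$ of weight $2$ and level $N$ without complex multiplication. Then for $n\geq1$ the coefficient $c^+(n)$ is transcendental if and only if $b(n)\neq0$.
\end{enumerate}
\end{theorem}

\begin{remark*}
The method does not apply to shadows of weight $k>2$, nor to general abelian varieties. It needs a Hodge structure whose $(1,-1)$-part is a line at each real place of $F$.
\end{remark*}

The idea of the proof is as follows. We place a power of $A\times\overline A$ in an orthogonal period domain of large dimension, by the construction of Kuga and Satake \cite{KS}. The hypothesis then provides a hypersurface through this point which is linear, with algebraic coefficients, in the coordinates used for Taylor expansions. This hypersurface is also stable under a large group defined over $F$, so it contains many Hecke translates of the point. We construct a modular form whose Taylor expansions along the hypersurface vanish to high order at finitely many Hecke translates. Using the group and Galois conjugation in turn, we propagate the vanishing to so many translates that the form must be zero.

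The extrapolation follows Baker's method, with Hecke translates in the role that division points play in the work of Baker and Stark \cite{BS}. Isogenies were used to produce algebraic values of a modular auxiliary function in the proof of the Mahler--Manin conjecture \cite{BDGP}. The vector fields which we use to estimate Taylor coefficients are the higher Ramanujan vector fields of Fonseca \cite{FonsecaR}.

The paper is organized as follows. In Section~\ref{secsetup} we construct the period domain and estimate Taylor coefficients at Hecke translates. Section~\ref{secproof} contains the proofs of the three theorems, the key steps being Propositions~\ref{propbalanced} and~\ref{propneighbors}. Section~\ref{secex} gives two examples.

\section{Taylor expansions at Hecke translates}\label{secsetup}

From here until the end of Section~\ref{secextra}, we assume that $A$ satisfies the hypotheses of Theorem~\ref{thmmain} but has no complex multiplication. We put $d:=[F:\Q]$ and write $\cO$ for the ring of integers of $F$.

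\subsection{The period relation}

The space $H_A:=H_1(A(\C),\Q)$ has dimension $2$ over $F$. It carries an alternating $F$-bilinear form $\psi_A$ whose trace is a polarization. After an isogeny, we may assume that $\cO$ acts on $A$ and that the polarization is principal. The commutant of $F$ in $\End(A)\otimes\Q$ is either $F$ or a CM extension of $F$, so in our case it is $F$.

We identify $H_A\otimes\C$ with de Rham homology. A vector or subspace is called \emph{algebraic} if it is defined over $\Qb$ for the de Rham structure, and likewise for linear maps. The Hodge decomposition is $H_A\otimes\C=\Fil_A\oplus\overline{\Fil}_A$, where $\Fil_A$ is algebraic. Both summands are sums of lines indexed by the embeddings $\iota\colon F\to\R$. By hypothesis and the polarization, the line $\overline{\Fil}_{A,\iota_0}$ is algebraic for some $\iota_0$.

Let $B$ be the complex conjugate of $A$. Complex conjugation $A(\C)\to B(\C)$ induces an $F$-linear map $\gamma\colon H_A\to H_B$. It identifies the integral homology groups, changes the sign of the polarization, and interchanges the two Hodge types. The antilinear map $x\mapsto\gamma\overline x$ preserves algebraicity, so $\overline{\Fil}_{B,\iota_0}$ is algebraic too.

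For $v\in\Hom_F(H_A,H_B)$, let $v^\dagger$ be the adjoint with respect to $\psi_A$ and $\psi_B$. Then $v^\dagger v$ is a scalar $Q(v)\in F$, the determinant of $v$. We write $(\ ,\ )$ for the symmetric bilinear form with $(v,v)=Q(v)$. The $F$-linear elements of $\Hom(A,B)\otimes\Q$ form a subspace which is either $0$ or $F\varphi$, where $\varphi$ is an isogeny. Let $V$ be its orthogonal complement, and put $r:=\dim_FV\in\{3,4\}$.

The map $\gamma$ is orthogonal to every map which preserves the Hodge types. Hence $\gamma\in V$. The elements of $V\otimes_{F,\iota_0}\C$ which preserve the Hodge types form an algebraic subspace of dimension $r-2\geq1$. We fix a non-zero algebraic vector $\xi$ in this subspace. Thus
\begin{equation}\label{eqrelation}
Q(\gamma)=-1\qquad\text{and}\qquad(\xi,\gamma)=0.
\end{equation}

Finally, for each $\iota$ we choose algebraic lines complementary to $\Fil_{A,\iota}$ and $\Fil_{B,\iota}$. We take the conjugate lines when $\iota=\iota_0$, and we make the choices correspond under $\varphi$ when $r=3$.

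\subsection{The period domain}

Let $n$ be a large integer depending only on $F$. It will be specified in the proof of Proposition~\ref{propneighbors}. Let $I:=F^n$ carry the sum of squares, and consider the quadratic spaces
\[
W:=V\oplus I,\qquad U:=F\gamma\oplus I,\qquad V_0:=V\cap\gamma^\perp,
\]
so that $W=V_0\oplus U$. Put $G:=\Spin(W)$ and $Z:=\Spin(I)$. We write $G(\R)$ for $G(F\otimes\R)$, and similarly for other groups and for $\C$.

Choose symmetric, pairwise anticommuting integer matrices $c_1,\dots,c_n$ of size $2^n$ with $c_i^2=1$. Let $\bA:=(A\times B)^{2^n}$, with the product polarization. Its rational homology is $H:=(H_A\oplus H_B)\otimes\Q^{2^n}$. We let $w=v+e\in W$ act on $H$ by
\[
\begin{pmatrix}0&v^\dagger\\ v&0\end{pmatrix}\otimes1+\begin{pmatrix}1&0\\0&-1\end{pmatrix}\otimes\sum_{i=1}^ne_ic_i.
\]
This operator is self-adjoint, and its square is $Q(w)$. Hence $G$ acts symplectically on $H$, and conjugation gives its usual action on $W$. The elements of $I$ act as endomorphisms of $\bA$ up to isogeny.

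Let $o$ be the Hodge filtration $\Fil\subset H\otimes\C$ of $\bA$, viewed as a point of the Siegel space of $H$. It is fixed by $Z(\R)$. Since $W$ is a sub-Hodge structure of $\End(H)$, so is the Lie algebra $\fg$ of $G$. Therefore the connected set $\cD:=G(\R)o$ is open in $G(\C)o$. Let $m$ be its complex dimension.

The lines chosen above give an algebraic Lagrangian complement to $\Fil$. This grades $\End(H\otimes\C)$, $W\otimes\C$, and $\fg\otimes\C$ in degrees $-1,0,1$, where operators of degree $1$ kill $\Fil$. The space $\fg^{-1}$ is abelian and algebraic, and $Y\mapsto\exp(Y)o$ is a chart of $\cD$ near $0\in\fg^{-1}$.

At the place $\iota_0$, the parts of $W$ of degree $1$ and $-1$ are isotropic lines, spanned by algebraic vectors $\omega$ and $\omega'$. Their orthogonal complement is the part of degree $0$, which contains $\xi$. The line $\C g\omega$ depends only on the point $go$, so we can define a hypersurface
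\[
\cL:=\{go\in\cD:\ (\xi,g\omega)=0\}.
\]

\begin{lemma}\label{lemleaf}
The hypersurface $\cL$ is stable under $\Spin(U)(\R)$. In the chart above it is an algebraic hyperplane $\fl\subset\fg^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{eqrelation}, $\xi$ is orthogonal to $U$, so $\Spin(U)$ fixes it. The $\iota_0$-component of $Y\in\fg^{-1}$ is a Clifford product $\omega'z$ with $z$ of degree $0$, and
\[
\exp(Y)\omega\equiv\omega-2(\omega,\omega')z\pmod{\C\omega'}.
\]
So $\cL$ is given by the linear equation $(\xi,z)=0$.
\end{proof}

We fix an algebraic symplectic basis $b$ of the de Rham homology of $\bA$, whose first half spans $\Fil$, and an algebraic basis of $\fl$. Let $K\subset\Qb$ be a number field over which these bases are defined, together with $A$, $B$, their polarizations and homomorphisms, and their $3$-torsion points.

\subsection{The Hecke translates}

Let $L_V\subset V$ be the lattice of maps which send $H_1(A,\Z)$ into $H_1(B,\Z)$. For a prime $\fp$ of $F$, let $\rho$ be the representation of $\Gal(\Qb/K)$ on $H_\fp:=H\otimes_FF_\fp$ given by the Tate module. The representations attached to $A$ and $B$ have the same determinant. So conjugation by $\rho(\sigma)$ induces an isometry of $W_\fp$, again denoted by $\rho(\sigma)$, which preserves $L_{V,\fp}$ and is trivial on $I_\fp$.

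\begin{lemma}\label{lemprime}
There are a prime $p\geq5$ which splits completely in $F$ and a principal prime $\fp\mid p$ with the following properties. The $\Z_p$-lattice $R:=L_{V,\fp}$ has an orthogonal basis contained in
\[
S:=\{v\in R:\ Q(v)=-1\},
\]
and $\Gal(\Qb/K)$ acts transitively on $S$.
\end{lemma}

\begin{proof}
Consider large primes $p$ which split completely in the field obtained from the Hilbert class field of $F$ by adjoining $\sqrt{-1}$ and, if $r=3$, $\sqrt{Q(\varphi)}$. For these, $R$ is unimodular of square discriminant, which gives the orthogonal basis.

By Faltings \cite{Faltings}, the representations $H_{A,\fp}$ and $H_{B,\fp}$ are absolutely irreducible on every open subgroup, and they are isomorphic on an open subgroup only if $r=3$. Let $\mathcal G$ be the derived group of the identity component of the $p$-adic algebraic monodromy group of $A\times B$. It maps onto each of $\SL(H_{A,\fp})$ and $\SL(H_{B,\fp})$. If $r=4$ it maps onto their product. Otherwise the two representations would differ on an open subgroup by a character, which has order at most $2$ because the determinants agree.

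For $p$ in a set of density one \cite[Theorem 3.17]{Larsen}, and in fact for all large $p$ \cite{Wintenberger}, the Galois image contains the image of a hyperspecial subgroup of the simply connected cover of $\mathcal G$. We choose such a $p$. Since the Galois group preserves the Tate modules, its image at $\fp$ contains $\SL_2(\Z_p)\times\SL_2(\Z_p)$ if $r=4$, and the diagonal $\SL_2(\Z_p)$ if $r=3$. In the first case $S$ consists of the integral matrices of determinant $-1$. In the second, $\varphi^{-1}S$ consists of the integral matrices with the eigenvalues $\pm Q(\varphi)^{-1/2}\in\Z_p^\times$. In both cases the action is transitive.
\end{proof}

Put $L:=L_V\oplus\cO^n$ and $\Lambda:=H_1(\bA,\Z)$. The form $Q$ is $\cO$-valued on $L$, and $L_\fp$ is unimodular. For a finite place $v$ of $F$, let $\mathcal K_v\subset G(F_v)$ be the compact open subgroup which preserves $L_v$ and $\Lambda_v$ and acts trivially on $\Lambda_v/3\Lambda_v$. In particular, $\mathcal K_\fp=\Spin(L_\fp)$. Let
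\[
\Gamma:=\{g\in G(F):\ g\in\mathcal K_v\text{ for all }v\neq\fp\}.
\]
By strong approximation \cite[Theorem 7.12]{PR}, $\Gamma$ is dense in $G(F_\fp)$ and also in $G(\R)$. Likewise, $Z(F)$ is dense in the group of finite adelic points of $Z$ away from $\fp$.

For $g\in\Gamma$ we put $L_g:=g^{-1}L$ and $\Lambda_g:=g^{-1}\Lambda$. These lattices differ from $L$ and $\Lambda$ only at $\fp$. We write $\|g\|$ for the $p$-adic operator norm of $g$ with respect to $\Lambda_\fp$. For $\sigma\in\Gal(\Qb/K)$, we choose $g^\sigma\in\Gamma$ in the coset $\mathcal K_\fp\,\rho(\sigma)g\rho(\sigma)^{-1}$. Then $\|g^\sigma\|=\|g\|$ and
\begin{equation}\label{eqconj}
L_{g^\sigma,\fp}=\rho(\sigma)L_{g,\fp},\qquad\Lambda_{g^\sigma,\fp}=\rho(\sigma)\Lambda_{g,\fp}.
\end{equation}

\subsection{Taylor coefficients of Siegel modular forms}

Let $\cA/K$ be the moduli space of principally polarized abelian varieties of dimension $\dim\bA$ with level $3$ structure, and let $\cH$ be its bundle of de Rham homology. Let $\cB\to\cA$ be the bundle of symplectic bases of $\cH$ whose first half spans the Hodge filtration. Siegel modular forms over $K$ are regular functions on $\cB$.

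If $y\in G(\C)$ and $yo\in\cD$, then the lattice $\Lambda$, the filtration $y\Fil$, and the basis $yb$ define a point $[y]\in\cB(\C)$. For $g\in\Gamma$, the point $[g]$ is the variety isogenous to $\bA$ with lattice $\Lambda_g$, equipped with the basis $b$. It is therefore algebraic, and $\sigma[g]=[g^\sigma]$ by \eqref{eqconj}.

Cusp forms of a suitable large weight embed $\cA$ in projective space. So we can fix cusp forms $f_0,\dots,f_m$ over $K$, all of one weight, such that $f_0(o)\neq0$ and the $f_i/f_0$ for $i\geq1$ are local coordinates on $\cD$ at $o$. From now on, $C$ and implied constants may depend on all the data fixed so far, but on nothing else.

Let $P\in\Z[X_0,\dots,X_m]$ be homogeneous of degree $T\geq1$, and let $|P|$ be the maximum of the absolute values of its coefficients. Put $\Phi:=P(f_0,\dots,f_m)$. On a small fixed closed ball $\BB\subset\fl$ around $0$, we define
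\[
\Phi_g(Y):=\Phi([g\exp Y])\qquad(g\in\Gamma).
\]
We write $\Phi_g^{(\alpha)}$ for the partial derivatives with respect to the chosen basis of $\fl$.

\begin{proposition}\label{propTaylor}
There is a positive integer $\mathsf{d}$, independent of $P$, for which the following hold. Let $t\geq1$ be an integer, let $g\in\Gamma$, and let $|\alpha|\leq T$.
\begin{enumerate}
\item We have $|\Phi_g^{(\alpha)}|\leq|P|(CT)^T$ on $\frac12\BB$.
\item The number $\Phi_g^{(\alpha)}(0)$ is algebraic, and $\sigma\big(\Phi_g^{(\alpha)}(0)\big)=\Phi_{g^\sigma}^{(\alpha)}(0)$ for $\sigma\in\Gal(\Qb/K)$.
\item If $\|g\|\leq p^t$, then $\mathsf{d}^{tT}\Phi_g^{(\alpha)}(0)$ is an algebraic integer, and all its conjugates over $\Q$ have absolute value at most $|P|(C^tT)^T$.
\item There are at most $C^t$ points $[g]$ with $\|g\|\leq p^t$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Petersson norm of a cusp form is bounded, and $G(\R)$ preserves the Hodge metric. So $f_i([g\exp Y])$ is bounded independently of $g$ and $Y\in\BB$. Cauchy's estimate gives (1). Part (4) follows by counting lattices between $p^t\Lambda$ and $p^{-t}\Lambda$.

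Let $\overline\cA$ be a smooth projective toroidal compactification. The bundle $\cH$ extends to it with its pairing and filtration. The Gauss--Manin connection $\nabla$ has logarithmic poles with nilpotent residues, and the logarithmic Kodaira--Spencer map is an isomorphism \cite[Chapters IV and VI]{FC}. Thus $\cB$ extends to a bundle of bases $\overline\cB\to\overline\cA$, and the connection form identifies the logarithmic tangent bundle of $\overline\cB$ with the symplectic Lie algebra. In particular, the matrix of a $K$-rational $Y\in\fl$ in the basis $b$ defines a vector field on $\overline\cB$ over $K$. Its integral curves include $\lambda\mapsto[y\exp(\lambda Y)]$. So $\Phi_g^{(\alpha)}(0)$ is obtained by applying $|\alpha|$ of these vector fields to $\Phi$ and evaluating at $[g]$. This proves (2).

For (3), cover $\overline\cA$ by finitely many affine charts, each with generators of its coordinate ring and a section of $\overline\cB$. Let $C_v\geq1$ denote constants, indexed by the places $v$ of $K$, which equal $1$ for almost all $v$. Since $\overline\cA$ is projective, each of its $\overline{K}_v$-points lies in a chart in which its coordinates are bounded by $C_v$. The section over such a chart defines a sup norm on the fiber of $\cH$, well defined up to a factor $C_v$. An isomorphism of vector bundles on a projective variety changes such norms by at most a factor $C_v$ (see \cite[Sections 2.6 and 2.7]{BG}).

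We claim that the basis vectors of $[g]$ have norm at most $C_v^t$. Call two self-dual lattices $\Lambda',\Lambda''$ neighbors if $p\Lambda'\subset\Lambda''\subset p^{-1}\Lambda'$. By the Cartan decomposition, $\Lambda$ and $\Lambda_g$ are joined by a chain of $t$ such steps. Pairs of neighbors are parametrized by a finite \'etale correspondence on $\cA$, on which the universal quasi-isogeny gives a horizontal isomorphism between the two pullbacks of $\cH$. Take a smooth projective compactification of the correspondence, with normal crossings boundary, to which both projections to $\overline\cA$ extend. Both pullbacks have nilpotent residues, so both are Deligne's canonical extension \cite[II.5]{Deligne}, and the isomorphism extends. Each step therefore changes norms by at most a factor $C_v$, which proves the claim.

Over a chart, the coordinate ring of $\overline\cB$ is generated by the coordinates of the chart and the entries of the matrix which compares the basis with the chosen section. At $[g]$ these are bounded by $C_v^t$ in a suitable chart. The derivative of $\Phi$ in question is a polynomial in them of degree at most $CT$. Its coefficients are bounded by $C_v^T$ for finite $v$, and the sum of their absolute values is at most $|P|(CT)^T$ for infinite $v$. This gives (3).
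\end{proof}

Let $\ord(g)$ be the order of vanishing of $\Phi_g$ at $0$. The function $\Phi_g$ is the restriction to $\cL$ of the translate by $g$ of a modular form, written in a local trivialization. Hence Lemma~\ref{lemleaf} shows that, for $h\in\Gamma\cap\Spin(U)$ and $Y\in\frac12\BB$,
\begin{equation}\label{eqord}
\ord(gh)=\ord_Y\Phi_g\qquad\text{if }ho=\exp(Y)o.
\end{equation}
In particular, $\ord(gz)=\ord(g)$ for $z\in\Gamma\cap Z(F)$.

\section{Proofs of Theorems \ref{thmTaylor}, \ref{thmmain}, and \ref{thmmock}}\label{secproof}

\subsection{Preliminary results on lattices}

For $j\geq1$ and $0\leq i\leq r$, let $\Gamma_{j,i}$ be the set of $g\in\Gamma$ for which there are pairwise orthogonal $\gamma_1,\dots,\gamma_i\in S$ with
\begin{equation}\label{eqtype}
p^jR+p^{j-1}(\Z_p\gamma_1+\dots+\Z_p\gamma_i)\ \subset\ L_{g,\fp}\cap V_\fp\ \subset\ R.
\end{equation}
We have $\Gamma_{j,i}\subset\Gamma_{j,0}$ and $\Gamma_{j+1,r}=\Gamma_{j,0}$. These sets are stable under $g\mapsto g^\sigma$ and under right multiplication by $\Gamma\cap Z(F)$. We put
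\[
X:=p^{j/d},\qquad\eps:=\tfrac1{50}.
\]
We fix a Euclidean norm on $W_\R:=W\otimes_\Q\R$ for which $V_0$, $F\gamma$, and $I$ are orthogonal and $|e|^2=\Tr Q(e)$ on $I_\R$. Orthogonal projections are denoted by $\pr$.

Let $g\in\Gamma_{j,0}$, and put $N:=L_g\cap I$ and $N^\sharp:=\pr_I(L_g)$. By \eqref{eqtype} we have $\pr_V(L_{g,\fp})\subset p^{-j}R$. So $N^\sharp/N\cong\pr_V(L_g)/(L_g\cap V)$ is a subquotient of $p^{-j}R/p^jR$. Also, the dual $L_g^\vee$ for the form $\Tr(\ ,\ )$ lies in $C^{-1}L_g$ for a fixed integer $C$, and $N^\vee=\pr_I(L_g^\vee)$. Consequently
\begin{equation}\label{eqN}
\fp^{2j}N^\sharp\subset N,\qquad[N^\sharp:N]\leq X^{2rd},\qquad\operatorname{covol}(N)\ll X^{rd}.
\end{equation}

\begin{lemma}\label{lemreduce}
For every $g\in\Gamma_{j,0}$ there is $z\in\Gamma\cap Z(F)$ with $\|gz\|\leq p^{Cj}$.
\end{lemma}

\begin{proof}
The integral lattice $N_\fp$ lies in a maximal lattice $N_0\subset I_\fp$. This is unimodular, so $N_\fp\subset N_0\subset N_\fp^\sharp$. By \eqref{eqN}, $L_{g,\fp}$ lies between $p^{2j}(R\oplus N_0)$ and $p^{-2j}(R\oplus N_0)$. The maximal lattices form one orbit under the orthogonal group, hence finitely many under $Z(F_\fp)$. Since $I$ is totally definite, they form finitely many orbits under $\Gamma\cap Z(F)$. After replacing $g$ by $gz$, we may therefore take $N_0$ from a fixed finite set. Then $g$ has norm at most $p^{Cj}$ on $W_\fp$. A bound of the same shape follows on $H_\fp$, because $G\to\operatorname{SO}(W)$ is finite.
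\end{proof}

We call $g\in\Gamma_{j,0}$ \emph{balanced} if $\pr_U(L_g)$ has no non-zero vector of length at most $X^{\eps-1}$. The dual of $L_g\cap U$ lies in $C^{-1}\pr_U(L_g)$. So for balanced $g$, the transference theorem of the geometry of numbers shows that
\begin{equation}\label{eqcover}
\text{every point of $U_\R$ lies within $CX^{1-\eps}$ of $L_g\cap U$.}
\end{equation}
A given $g$ need not be balanced, but most of its conjugates are.

\begin{proposition}\label{propbalanced}
Let $g\in\Gamma_{j,0}$. The set of $\sigma\in\Gal(\Qb/K)$ for which $g^\sigma$ is not balanced has Haar measure $O(p^{-j/4})$.
\end{proposition}

\begin{proof}
We may assume that $j$ is large. Suppose that $v+e\in L_{g^\sigma}$, with $v\in V$ and $e\in I$, has a non-zero projection to $U$ of length at most $X^{\eps-1}$. This projection is $e-\beta\gamma$, where $\beta:=(v,\gamma)$. If $e=0$, then $v\in L_V$ by \eqref{eqtype}, so $\beta$ is a non-zero element of $\frac12\cO$ and cannot be so small. Hence $e\neq0$.

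We first count the possible pairs $(\beta,e)$. Since $\beta\in\frac12\fp^{-j}$, there are $O(X^{d\eps})$ choices for $\beta$. The vector $e$ lies in $N^\sharp$, which does not depend on $\sigma$ because $\rho(\sigma)$ is trivial on $I_\fp$. Suppose that $N^\sharp$ contains $\ell$ vectors of length at most $X^{\eps-1}$ which are independent over $\Z$. Their span meets $N$ in a sublattice of index at most $X^{8d}$. This sublattice has covolume $\gg1$, as $Q$ is integral on $N$. Thus $X^{\ell(\eps-1)+8d}\gg1$, and so $\ell\leq9d$. Moreover, $Q(N^\sharp)\subset\fp^{-2j}$, so non-zero vectors of $N^\sharp$ have length at least $X^{-1}$. There are therefore $O(X^{9d\eps})$ choices for $e$, and $O(p^{10\eps j})$ pairs in all.

Now fix $(\beta,e)$, and choose $v_1\in V_\fp$ with $v_1+e\in L_{g,\fp}$. Let $a\geq0$ be minimal with $p^av_1\in R$. Then $Q(e)$ is a non-zero element of $\fp^{-2a}$, so
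\[
p^{-2a}\leq\Nm Q(e)\leq X^{2d(\eps-1)},\qquad\text{that is,}\qquad a\geq(1-\eps)j.
\]
By \eqref{eqconj} and \eqref{eqtype} we have $v\equiv\rho(\sigma)v_1\pmod R$. Hence $\gamma':=\rho(\sigma)^{-1}\gamma$ satisfies
\begin{equation}\label{eqlinear}
(p^av_1,\gamma')\equiv p^a\beta\pmod{p^a},
\end{equation}
and $p^av_1$ is primitive in $R$.

By Lemma~\ref{lemprime}, $\gamma'$ is uniformly distributed on the image of $S$ in $R/p^aR$, which has $\gg p^{a(r-1)}$ elements. Use \eqref{eqlinear} to eliminate one coordinate. The condition $Q(\gamma')\equiv-1$ becomes a quadratic congruence in $r-1$ variables. Its quadratic part is non-zero modulo $p$, since a hyperplane in a non-degenerate space of dimension $r\geq3$ is not totally isotropic. So it has at most $2p^{a(r-2)+a/2}$ solutions modulo $p^a$. Thus \eqref{eqlinear} holds with probability $O(p^{-a/2})$. The result follows since $10\eps-\frac12(1-\eps)<-\frac14$.
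\end{proof}

\subsection{Hecke translates on the hypersurface}

For $e\in I_\R$, put $u(e):=\sqrt{1+Q(e)}\,\gamma+e$, with the totally positive square root. Then $Q(u(e))=-1$. The next result provides many points of $\cL$ near $o$ at which the lattice \eqref{eqtype} is under control.

\begin{proposition}\label{propneighbors}
If $n$ is large enough in terms of $F$, then the following holds for all large $j$. Let $g\in\Gamma_{j,0}$ be balanced, and let $e\in I_\R$ with $|e|\leq1$. Then there is $h\in\Gamma\cap\Spin(U)$ such that $|h\gamma-u(e)|\ll X^{-\eps/8}$ and
\begin{equation}\label{eqnewtype}
L_{gh,\fp}\cap V_\fp=(L_{g,\fp}\cap V_{0,\fp})\oplus p^{j-1}\Z_p\gamma.
\end{equation}
\end{proposition}

\begin{proof}
Put $u_*:=u(e)$ and $M:=L_g\cap U$. Let $\varpi$ be a generator of $\fp^{j-1}$ all of whose conjugates have absolute value $\asymp X$. We will find $x\in M$ near $\varpi u_*$ with $Q(x)=-\varpi^2$. Below, $\kappa$ denotes positive constants which depend only on $F$. We take $\delta>0$ so small that $\kappa\delta\leq\eps/2$ for each of them, and we then take $n$ with $(n-32d-1)\delta>5$.

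\emph{Step 1: two fixed moduli.} There is an integer $m_1\geq1$ such that every totally positive element of $m_1\cO$ is a sum of $4d$ squares in $\cO$. Indeed, choose $\beta_1,\dots,\beta_d\in\cO$ whose squares point nearly along the coordinate axes of $F\otimes\R$. By Dirichlet's unit theorem, every totally positive element lies in the cone spanned by the $\beta_i^2$ after multiplication by the square of a unit. Now take $m_1:=[\cO:\sum\Z\beta_i^2]$ and apply Lagrange's theorem.

There is also a positive multiple $m_2$ of $p$ with the following property. For $v\neq\fp$, every $u\in U_v$ with $Q(u)=-1$ and $u\equiv\gamma\pmod{m_2L_v}$ lies in the orbit of $\gamma$ under $\mathcal K_v\cap\Spin(U)$. Indeed, this orbit is always open in the quadric, and for almost all $v$ it contains all integral points of the quadric by Witt's theorem.

\emph{Step 2: short vectors.} By \eqref{eqN} and the counting form of Minkowski's theorem, $N$ has $\gg X^{nd\delta-4d}$ points of length at most $\frac12X^\delta$. We choose successively $16d$ non-zero, pairwise orthogonal vectors $y_i\in N$ with
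\[
|y_i|\leq X^\delta,\qquad|(y_i,u_*)|\leq X^{-1}.
\]
Each is obtained as a difference of two of these points by the box principle. The inner products with the earlier $y_i$ take $O(X^{32d^2\delta})$ values, and the inner product with $u_*$ falls into $O(X^{d(1+\delta)})$ boxes of diameter $X^{-1}$. By the choice of $n$, there are more points than boxes.

Divide the $y_i$ into groups of four. For each group, the form $\sum Q(y_i)t_i^2-t_0^2$ has five variables and is indefinite at every real place. It is therefore isotropic over $F$. By Raghavan's extension of Cassels' theorem \cite{Raghavan}, an isotropic form over $\cO$ has a non-trivial integral zero whose size is bounded by a fixed power of the size of its coefficients. Here this bound is $O(X^{\kappa\delta})$, and $t_0\neq0$ since $I$ is definite. So each group yields a vector $\sum t_iy_i$ on which $Q$ is a non-zero square. Let $c$ be the product of the integers $|\Nm t_0|$, and multiply each of these vectors by its $c/t_0\in\cO$. We obtain pairwise orthogonal $y_1',\dots,y_{4d}'\in N$ with
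\[
Q(y_i')=c^2,\qquad c,\ |y_i'|\ll X^{\kappa\delta},\qquad|(y_i',u_*)|\ll X^{\kappa\delta-1}.
\]

Let $U'\subset U$ be the orthogonal complement of the $y_i'$, and put $M':=M\cap U'$. Since $2c^2\pr_{U'}(M)\subset M'$, it follows from \eqref{eqcover} that every point of $U'_\R$ lies within $O(X^{1-\eps+\kappa\delta})$ of $M'$. Moreover, $u_*$ lies within $O(X^{\kappa\delta-1})$ of $U'_\R$.

\emph{Step 3: the quadratic equation.} The lattice $M'_\fp$ is a direct summand of corank $r-1+4d$ in the unimodular lattice $L_{g,\fp}$. It thus has a unimodular Jordan component of rank at least $3$. So it contains isotropic vectors $w,w'$ with $(w,w')=1$. Put $m_3:=m_1m_2^2c^2$, and consider the class modulo $m_3M'$ defined by
\[
x_1\equiv w'-\tfrac12\varpi^2w\pmod{m_3M'_\fp},\qquad x_1\equiv\varpi\gamma\pmod{m_3M'_v}\quad(v\neq\fp).
\]
On this class, $Q(x_1)\equiv-\varpi^2\pmod{m_3}$ and $(x_1,w)$ is a unit at $\fp$. By Step 2, we can choose $x_1\in M'$ in the class with
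\[
\big|x_1-(1+X^{-\eps/4})\varpi u_*\big|\ll X^{1-\eps+\kappa\delta}\leq X^{1-\eps/2}.
\]
Then
\[
-\varpi^2-Q(x_1)=2X^{-\eps/4}\varpi^2+O(X^{2-\eps/2})
\]
is a totally positive element of $m_3\cO$. By Step 1 it equals $Q(x_2)$ for some $x_2\in m_2\sum\cO y_i'$, and $|x_2|\ll X^{1-\eps/8}$. Put $x:=x_1+x_2\in M$ and $u:=x/\varpi$. Then
\[
Q(u)=-1,\qquad|u-u_*|\ll X^{-\eps/8},\qquad u\equiv\gamma\pmod{m_2L_v}\quad(v\neq\fp).
\]

\emph{Step 4: the element $h$.} The reflection in $\gamma$ followed by the reflection in $\gamma+u$ sends $\gamma$ to $u$. The spinor norm of this isometry is $2-2(u,\gamma)$. It is totally positive, and so it is also the spinor norm of an element of $\operatorname{SO}(I)(F)$. Hence $u=h_1\gamma$ for some $h_1\in\Spin(U)(F)$. By Step 1, the coset $h_1Z(F_v)$ meets $\mathcal K_v$ for every $v\neq\fp$. Strong approximation for $Z$ now gives $h\in h_1Z(F)\cap\Gamma$, and $h\gamma=u$.

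Finally, let $v_0\in V_{0,\fp}$ and $a\in\Q_p$. The vector $v_0+a\gamma$ lies in $L_{gh,\fp}$ if and only if $v_0+au\in L_{g,\fp}$. In that case, pairing with $w$ shows that $a/\varpi\in\Z_p$, since $(x,w)=(x_1,w)$ is a unit. Then $au\in\Z_px$ lies in $L_{g,\fp}$, and so does $v_0$. The converse is clear, and \eqref{eqnewtype} follows.
\end{proof}

\subsection{Extrapolation and proof of Theorem \ref{thmmain}}\label{secextra}

We need a Schwarz lemma for zeros which are dense in a real cube. Estimates of this kind go back to Masser \cite{Masser}.

\begin{lemma}\label{lemSchwarz}
Let $\Psi$ be holomorphic near the polydisc $\{\max|z_i|\leq2\}\subset\C^\ell$, and let $0<\theta\leq\frac18$. Suppose that every point of $[-1,1]^\ell$ lies within distance $\theta$ of a zero of $\Psi$ of order at least $T'$. Then
\[
|\Psi(0)|\leq\exp\big(-T'/\sqrt{8\theta}\big)\sup|\Psi|,
\]
where the supremum is taken over the polydisc.
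\end{lemma}

\begin{proof}
We may assume that $\Psi\neq0$. For $0\leq t\leq1$, the ellipse $\mathcal E_t:=\{\cos z:|\operatorname{Im}z|\leq t\}$ lies in the disc of radius $2$ and contains all points within $t^2/2$ of $[-1,1]$. By the three lines theorem, $\mu(t):=\log\max_{\mathcal E_t^\ell}|\Psi|$ is convex. Let the maximum of $|\Psi|$ on the cube be attained at $z_1$, and let $z_0$ be a zero as in the hypothesis within $\theta$ of $z_1$. Apply the classical Schwarz lemma to $\lambda\mapsto\Psi(z_0+\lambda(z_1-z_0))$ on $|\lambda|\leq3$. This gives $\mu(\sqrt{8\theta})\geq\mu(0)+T'$. By convexity, $\mu(1)\geq\mu(0)+T'/\sqrt{8\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Let $j_0$ be a large integer. The constants below do not depend on it.

\emph{Step 1: the auxiliary form.} By Lemma~\ref{lemreduce}, \eqref{eqord}, and Proposition~\ref{propTaylor}, the condition
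\begin{equation}\label{eqstart}
\ord(g)\geq T\qquad\text{for all }g\in\Gamma_{j_0,0}
\end{equation}
follows from at most $C^{j_0}T^{m-1}$ linear equations in the coefficients of $P$, since $\dim\fl=m-1$. These equations have algebraic coefficients and absolute logarithmic height $O(T(j_0+\log T))$. We may include all their conjugates over $\Q$ in this count. There are at least $T^m/m!$ unknowns. Choose $T$ with $\log T\ll j_0$ so that there are at least twice as many unknowns as equations. Siegel's lemma \cite[Section 2.9]{BG} then gives a non-zero $P$ which satisfies \eqref{eqstart} and $\log|P|\ll Tj_0$. By the choice of the $f_i$, the form $\Phi$ does not vanish identically on $\cD$.

\emph{Step 2: extrapolation.} Let $j>j_0$, $0\leq i<r$, and $T':=\lceil T/j^2\rceil$. We claim that, for every integer $T_1\leq T$,
\begin{equation}\label{eqstep}
\ord\geq T_1\text{ on }\Gamma_{j,i+1}\quad\Longrightarrow\quad\ord\geq T_1-T'+1\text{ on }\Gamma_{j,i}.
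\end{equation}
Let $g\in\Gamma_{j,i}$ and $|\alpha|\leq T_1-T'$. We must show that $\Phi_g^{(\alpha)}(0)=0$. By Lemma~\ref{lemreduce}, we may assume that $\|g\|\leq p^t$ with $t\ll j$.

By Lemma~\ref{lemprime} and Witt cancellation, the vectors $\gamma_1,\dots,\gamma_i$ in \eqref{eqtype} are all orthogonal to some $\gamma_{i+1}\in S$. Call $\sigma\in\Gal(\Qb/K)$ \emph{good} if $g^\sigma$ is balanced and $\rho(\sigma)\gamma_{i+1}\equiv\gamma\pmod{pR}$. By Lemma~\ref{lemprime} and Proposition~\ref{propbalanced}, the good $\sigma$ have measure at least $\frac12p^{-r}$.

Let $\sigma$ be good, and put $\gamma':=\rho(\sigma)\gamma_{i+1}$. The reflection in $\gamma'$ followed by the reflection in $\gamma+\gamma'$ is an isometry of $R$ which is trivial modulo $p$ and sends $\gamma'$ to $\gamma$. Applying it to $\rho(\sigma)\gamma_1,\dots,\rho(\sigma)\gamma_i$, we see that \eqref{eqtype} holds for $g^\sigma$ with $i$ vectors lying in $V_{0,\fp}$. By \eqref{eqnewtype}, every $h$ which Proposition~\ref{propneighbors} provides for $g^\sigma$ therefore satisfies
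\begin{equation}\label{eqold}
g^\sigma h\in\Gamma_{j,i+1}.
\end{equation}

The stabilizer of $\gamma$ in $\Spin(U)(\R)$ is $Z(\R)$, which fixes $o$. So for $h\in\Spin(U)(\R)$, the point $ho\in\cL$ depends only on $h\gamma$. If $h\gamma=u(e)$ with $e$ small, we write it as $\exp(Y(e))o$. The map $e\mapsto Y(e)\in\fl$ is real analytic with $Y(0)=0$. It extends holomorphically to a fixed small polydisc in $I\otimes_\Q\C$, with values in $\frac12\BB$. Put
\[
\Psi(e):=\Phi_{g^\sigma}^{(\alpha)}(Y(e)).
\]
By \eqref{eqord}, \eqref{eqold}, and Proposition~\ref{propneighbors}, every point of a fixed real cube around $0$ lies within $O(X^{-\eps/8})$ of a zero of $\Psi$ of order at least $T_1-|\alpha|\geq T'$. We rescale and apply Lemma~\ref{lemSchwarz}. With parts (1) and (2) of Proposition~\ref{propTaylor}, this gives
\[
\log\big|\sigma\big(\Phi_g^{(\alpha)}(0)\big)\big|=\log|\Psi(0)|\leq CTj-C^{-1}T'X^{\eps/16}.
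\]

Now $\mathsf{d}^{tT}\Phi_g^{(\alpha)}(0)$ is an algebraic integer whose conjugates are all at most $e^{CTj}$ in absolute value. The last estimate applies to a proportion at least $\frac12p^{-r}[K:\Q]^{-1}$ of them. If this integer were non-zero, its norm would give $T'X^{\eps/16}\ll Tj$, and hence
\[
p^{\eps j/(16d)}\ll j^3.
\]
This is false for all $j>j_0$ when $j_0$ is large. So \eqref{eqstep} holds.

\emph{Step 3: conclusion.} We start from \eqref{eqstart} and apply \eqref{eqstep} repeatedly, using $\Gamma_{j+1,r}=\Gamma_{j,0}$. Each step loses $T'-1\leq T/j^2$ in the order, and $\sum_{j>j_0}rT/j^2<T$. Therefore $\Phi([g])=0$ on every $\Gamma_{j,0}$, that is,
\begin{equation}\label{eqvanish}
\Phi([g])=0\qquad\text{for all $g\in\Gamma$ with }L_{g,\fp}\cap V_\fp\subset R.
\end{equation}

Let $g\in\Gamma$ be arbitrary. The image of $\{w\in L_\fp:gw\in pL_\fp\}$ in $L_\fp/pL_\fp$ is totally isotropic. Enlarge it to a maximal totally isotropic subspace $J$, with basis $(w_i)$, and let $(w_i')$ be a dual totally isotropic family. The vectors $w_i'-\frac12w_i$ for $i\leq r$ span a space isometric to $R/pR$ which meets $J$ trivially. By Witt's theorem, this space is the image of $R/pR$ under some $a\in\mathcal K_\fp$, since the determinant and spinor norm can be adjusted on the orthogonal complement. Then $ga$ sends no primitive vector of $R$ into $pL_\fp$. This is the condition in \eqref{eqvanish}.

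Only the class of $a$ modulo $p$ matters, so $a$ can be taken from a fixed finite set $\{a_1,\dots,a_\ell\}\subset\Gamma$. Thus $\prod_i\Phi([ga_i])=0$ for all $g\in\Gamma$, and by density for all $g\in G(\R)$. The factors are real analytic and $G(\R)$ is connected, so one of them vanishes identically. Hence $\Phi$ vanishes on $\cD$, which contradicts Step 1.
\end{proof}

\subsection{Taylor coefficients and mock modular forms}

\begin{proof}[Proof of Theorem \ref{thmTaylor}]
(1) The lattice $2\pi\eta(\tau_0)^2(\Z+\Z\tau_0)$ gives a curve $y^2=4x^3-g_2x-g_3$ over $\Qb$. With $s$ as in \eqref{eqs}, the function $\zeta(z)-sz-\pi\overline z/\operatorname{covol}$ is periodic, where $\zeta$ is the Weierstrass zeta function. So $H^{0,1}$ is spanned by the class of $(x+s)\,dx/y$. By Theorem~\ref{thmmain} with $F=\Q$, the number $s$ is transcendental.

Let $\vartheta^{[\ell]}f$ be the modified Serre derivatives of $f$, which are modular forms of weight $k+2\ell$ with algebraic Fourier coefficients. The numbers $a_\ell:=\vartheta^{[\ell]}f(\tau_0)/\eta(\tau_0)^{2k+4\ell}$ are algebraic because $j(\tau_0)$ is. The relation between the Cohen--Kuznetsov series for $\partial$ and $\vartheta$ \cite[Section 5.2]{Zagier} gives
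\[
\frac{\partial^nf(\tau_0)}{\eta(\tau_0)^{2k+4n}}=\sum_{\ell=0}^n\binom n\ell(k+\ell)(k+\ell+1)\cdots(k+n-1)\,a_\ell\,s^{n-\ell}.
\]
By \eqref{eqtaylor}, the first non-zero $a_\ell$ has $\ell=\nu:=\ord_{\tau_0}f$. So for $n\geq\nu$ the right-hand side is a polynomial in $s$ over $\Qb$ of exact degree $n-\nu$. This proves (1).

(2) At CM points the statement is classical. Conversely, suppose that $\Omega$ exists. Then every homogeneous polynomial of weight $w$ in the $\partial^nf$, with algebraic coefficients, has its value at $\tau_0$ in $\Qb\,\Omega^{2w}$. These polynomials are preserved by $\partial$, and they include the holomorphic modular form
\[
f_1:=kf\,\partial^2f-(k+1)(\partial f)^2=kf\,D^2f-(k+1)(Df)^2
\]
of weight $2k+4$. By \eqref{eqtaylor}, the modular function $\phi:=f_1^{4k}/f^{8k+16}$ therefore takes a value in $\Qb\cup\{\infty\}$ at $\tau_0$.

The function $\phi$ is not constant. Otherwise $u:=f^{-1/k}$ would locally satisfy $D^2u=cu^{-3}$ for a constant $c$. This implies $D^3(u^2)=0$, which is impossible since $f$ is periodic and non-constant. As $\phi$ has algebraic Fourier coefficients, it follows that $j(\tau_0)$ is algebraic. The case $n=\nu$ of the displayed formula shows that $\Omega/\eta(\tau_0)$ is algebraic. By (1) with $n=\nu+1$, $\tau_0$ is a CM point.
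\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmock}]
For a cusp form $g$ of weight $2$, put $\omega_g:=g\,dq/q$. Let $g$ be the shadow of $\cM$. The $(1,0)$-part of $d\cM$ is the differential of the second kind
\[
\omega_\cM:=\sum_nn\,c^+(n)q^n\,\frac{dq}q
\]
on $X_1(N)$, and the $(0,1)$-part is a non-zero multiple of $\overline{\omega_g}$. Hence the class of $\omega_\cM$ in $H^1(X_1(N),\C)$ is a non-zero multiple of the class of $\overline{\omega_g}$ (compare \cite{FonsecaP}).

(1) If all $c^+(n)$ are algebraic, then $\omega_\cM$ is defined over $\Qb$. Its class is then an algebraic element of $H^{0,1}$. The Jacobian of $X_1(N)$ is isogenous to a product of abelian varieties attached to newforms. For a newform without complex multiplication, this variety is isogenous over $\Qb$ to a power of a simple variety $A$ without complex multiplication. Moreover, $\End(A)\otimes\Q$ is either a totally real field of degree $\dim A$, or a totally indefinite quaternion algebra over a totally real field of degree $\frac12\dim A$ \cite{Ribet,Pyle}. In both cases it contains a totally real field of degree $\dim A$. By Theorem~\ref{thmmain}, the class of $\omega_\cM$ has no component along these factors. Neither does $\omega_g$, which proves (1).

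(2) Put $g^c:=\sum\overline{b(n)}q^n$. By multiplicity one, the classes of $\omega_{g^c}$ and $\overline{\omega_g}$ span a Hecke eigenspace $\mathcal V$, which is therefore defined over $\Qb$. The polar parts of $\omega_\cM$ are algebraic, so there is a differential $\omega_0$ over $\Qb$ with the same polar parts. Its class lies in $\mathcal V+H^{1,0}$. After changing $\omega_0$ by a holomorphic differential over $\Qb$, we may assume that its class lies in $\mathcal V$. Then $\omega_\cM-\omega_0=\alpha\,\omega_{g^c}$ for some $\alpha\in\C$, and so
\[
n\,c^+(n)-\alpha\,\overline{b(n)}\in\Qb\qquad(n\geq1).
\]
By the proof of (1), $\omega_\cM$ is not defined over $\Qb$. Hence $\alpha$ is transcendental.
\end{proof}

\section{Examples}\label{secex}

We conclude with two explicit instances of the theorems.

\begin{example}
Consider the function $\theta_3(\tau)=\sum_{n\in\Z}e^{\pi in^2\tau}$ studied in \cite{Romik,GMR}. Let $\lambda\in(0,1)$ be algebraic. Write $\mathsf K,\mathsf E$ for the complete elliptic integrals with modulus $\sqrt\lambda$, and $\mathsf K',\mathsf E'$ for the complementary ones. At $\tau_0=i\mathsf K'/\mathsf K$ we have the classical formulas
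\[
\theta_3^2=\frac{2\mathsf K}\pi,\qquad\frac{D\theta_3}{\theta_3}=\frac{\mathsf K}{2\pi^2}\big(\mathsf E-(1-\lambda)\mathsf K\big).
\]
With Legendre's relation, they give
\[
\frac{\partial\theta_3(\tau_0)}{\theta_3(\tau_0)^5}=\frac1{16}\left(\frac{\mathsf E}{\mathsf K}-\frac{\mathsf E'}{\mathsf K'}+2\lambda-1\right).
\]
For $\lambda=\frac12$ we have $\tau_0=i$, and we recover the vanishing of the first coefficient in Romik's expansion. Theorem~\ref{thmTaylor} shows that $\mathsf E/\mathsf K-\mathsf E'/\mathsf K'$ is algebraic if and only if $(\mathsf K'/\mathsf K)^2$ is rational. For instance, it is transcendental for $\lambda=\frac13$, since $j(\tau_0)=21952/9$ is not an algebraic integer.
\end{example}

\begin{example}
The curve $X_0(11)$ has no complex multiplication. Fonseca \cite[Section 1.3]{FonsecaP} shows that, up to sign and the addition of a rational number, the quotient of periods in \eqref{eqs} for this curve is the coefficient of $q$ in the Poincar\'e series of weight $2$, level $11$, and index $-1$. This coefficient is
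\[
-2\pi\sum_{\substack{c\geq1\\11\mid c}}\frac{K(-1,1;c)}{c}\,I_1\!\left(\frac{4\pi}c\right)=-0.952086\ldots,
\]
where $K(-1,1;c)$ is a Kloosterman sum and $I_1$ is a Bessel function. It is therefore transcendental. By the formula of Petersson and Rademacher for the coefficients of $j$, the same expression summed over all $c\geq1$ equals $-196884$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BS} A. Baker and H. M. Stark, \emph{On a fundamental inequality in number theory}, Ann. of Math. \textbf{94} (1971), 190--199.

\bibitem{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain, and G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BOR} J. H. Bruinier, K. Ono, and R. C. Rhoades, \emph{Differential operators for harmonic weak Maass forms and the vanishing of Hecke eigenvalues}, Math. Ann. \textbf{342} (2008), 673--693.

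\bibitem{Chudnovsky} G. V. Chudnovsky, \emph{Contributions to the theory of transcendental numbers}, Math. Surveys Monogr. 19, Amer. Math. Soc., 1984.

\bibitem{DG} B. Datskovsky and P. Guerzhoy, \emph{$p$-adic interpolation of Taylor coefficients of modular forms}, Math. Ann. \textbf{340} (2008), 465--476.

\bibitem{Deligne} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{Faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{FonsecaP} T. J. Fonseca, \emph{On coefficients of Poincar\'e series and single-valued periods of modular forms}, Res. Math. Sci. \textbf{7} (2020); arXiv:1912.02277.

\bibitem{FonsecaR} T. J. Fonseca, \emph{Higher Ramanujan equations and periods of abelian varieties}, Mem. Amer. Math. Soc. \textbf{281} (2023).

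\bibitem{GKO} P. Guerzhoy, Z. A. Kent, and K. Ono, \emph{$p$-adic coupling of mock modular forms and shadows}, Proc. Natl. Acad. Sci. USA \textbf{107} (2010), 6169--6174.

\bibitem{GMR} P. Guerzhoy, M. H. Mertens, and L. Rolen, \emph{Periodicities for Taylor coefficients of half-integral weight modular forms}, Pacific J. Math. \textbf{307} (2020), 137--157.

\bibitem{Katz} N. M. Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. \textbf{104} (1976), 459--571.

\bibitem{KM} C. Krattenthaler and T. W. M\"uller, \emph{The congruence properties of Romik's sequence of Taylor coefficients of Jacobi's theta function $\theta_3$}, arXiv:2304.11471.

\bibitem{KS} M. Kuga and I. Satake, \emph{Abelian varieties attached to polarized $K_3$-surfaces}, Math. Ann. \textbf{169} (1967), 239--242.

\bibitem{Larsen} M. Larsen, \emph{Maximality of Galois actions for compatible systems}, Duke Math. J. \textbf{80} (1995), 601--630.

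\bibitem{LS} H. Larson and G. Smith, \emph{Congruence properties of Taylor coefficients of modular forms}, Int. J. Number Theory \textbf{10} (2014), 1501--1518.

\bibitem{Masser} D. Masser, \emph{Elliptic functions and transcendence}, Lecture Notes in Math. 437, Springer, 1975.

\bibitem{OR} C. O'Sullivan and M. S. Risager, \emph{Non-vanishing of Taylor coefficients and Poincar\'e series}, Ramanujan J. \textbf{30} (2013), 67--100.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Pyle} E. E. Pyle, \emph{Abelian varieties over $\Q$ with large endomorphism algebras and their simple components over $\Qb$}, in: Modular curves and abelian varieties, Progr. Math. 224, Birkh\"auser, 2004, 189--239.

\bibitem{Raghavan} S. Raghavan, \emph{Bounds for minimal solutions of diophantine equations}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1975), 109--114.

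\bibitem{Ribet} K. A. Ribet, \emph{Twists of modular forms and endomorphisms of abelian varieties}, Math. Ann. \textbf{253} (1980), 43--62.

\bibitem{Romik} D. Romik, \emph{The Taylor coefficients of the Jacobi theta constant $\theta_3$}, Ramanujan J. \textbf{52} (2020), 275--290.

\bibitem{Wintenberger} J.-P. Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. Reine Angew. Math. \textbf{553} (2002), 1--16.

\bibitem{Wustholz} G. W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. \textbf{129} (1989), 501--517.

\bibitem{Zagier} D. Zagier, \emph{Elliptic modular forms and their applications}, in: The 1-2-3 of modular forms, Springer, 2008, 1--103.

\end{thebibliography}

\end{document}
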